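\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbc}{\mathbb C}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\bbb}{\mathbb B}
\newcommand{\cala}{\mathcal A}
\newcommand{\calc}{\mathcal C}
\newcommand{\calm}{\mathcal M}
\newcommand{\caln}{\mathcal N}
\newcommand{\calq}{\mathcal Q}
\newcommand{\calu}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\Map}{Map}

\title{Hamiltonian loops of zero Hofer norm}
\author{Claude}
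\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\bf null class} of a symplectic manifold is a homotopy class of Hamiltonian loops that has
representatives of arbitrarily small Hofer length. We construct null classes of infinite order on
closed simply connected symplectic manifolds of every dimension $2n\geq 6$, and on a projective
threefold. Thus the Hofer pseudo-metric on the universal cover of the Hamiltonian group of a closed
manifold can be degenerate.
\end{abstract}

\tableofcontents

\section{Introduction}\label{S.intro}

Let $(X,\omega)$ be a closed connected symplectic manifold, and give its Hamiltonian group
$\Ham(X)$ the $C^\infty$-topology. The path generated by a Hamiltonian $H_t$ has {\bf Hofer length}
$\int_0^1(\max H_t-\min H_t)\,dt$. A theorem of Hofer \cite{Ho}, extended to all symplectic manifolds
by Lalonde and McDuff \cite{LM1}, says that the paths joining two distinct elements of $\Ham(X)$
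cannot be arbitrarily short. We ask whether the loops in a non-trivial homotopy class can be.

\begin{Definition}\label{D.null}
The {\bf Hofer norm} $\|\gamma\|$ of $\gamma\in\pi_1(\Ham(X))$ is the infimum of the Hofer lengths of
the smooth loops representing $\gamma$. If $\|\gamma\|=0$, we call $\gamma$ a {\bf null class}.
The null classes form a subgroup $\Null(X)$ of $\pi_1(\Ham(X))$.
\end{Definition}

By the theorem just quoted, the Hofer pseudo-metric on the universal cover of $\Ham(X)$ is a metric
exactly when $\Null(X)=0$. Whether this holds for every closed $X$ is a long-standing question in
Hofer geometry; see \cite[\S 7.3]{Po} and \cite{M4}. A positive answer would follow from the weak
injectivity radius conjecture of Lalonde and Savelyev \cite{LS}, which we read in the
$C^\infty$-topology. It asserts that some Hofer ball around the identity contracts inside $\Ham(X)$.
We show that \emph{the answer is negative in every dimension $2n\geq 6$}, and that the conjecture
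fails in every dimension $2n\geq 4$.

Our construction resembles the description of simple Hamiltonian manifolds by Hausmann and Holm
\cite[\S\S 4--6]{HH}. They cut such a manifold along a level of its moment map. The level is a circle
bundle over the reduced space. The ways of gluing the halves back together are parametrized by the
extended gauge group of this bundle, modulo automorphisms that extend over one of the halves.
We let a similar gluing map vary in a family, inside a subgroup $SU(2)$ of the extended gauge group. This
produces Hamiltonian loops. Their homotopy classes do not depend on the level of the cut, but their
lengths are bounded by a multiple of the area of the reduced space at that level. We arrange for this
area to tend to zero, on a side over which the family does not extend.

In Section~\ref{S.prelim} we build the two halves. We glue them in Section~\ref{S.gluing}, and show
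that the resulting classes are null (Theorem~\ref{T.short}). It remains to prove that they are
non-trivial. In Section~\ref{S.spheres}, we determine a moduli space of holomorphic spheres of minimal
area in the associated fibration (Proposition~\ref{P.moduli}). In Section~\ref{S.coh}, a Hopf invariant
shows that this family of spheres does not bound (Theorem~\ref{T.order}). No bubbling occurs, so only
the classical theory of holomorphic curves is needed. The main results,
Theorems~\ref{T.simply} and~\ref{T.product} and Corollary~\ref{C.main}, are deduced in
Section~\ref{S.examples}. We do not know whether a closed $4$-manifold can have a non-trivial null class.

Work on the Hofer norm for closed manifolds has mostly produced lower bounds, as in
\cite{LM2,Po,M4}. As far as we know, no closed manifold with a non-trivial null class had been found.
For open manifolds with a contracting Liouville flow, Polterovich observed that every compactly
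supported loop can be made short \cite[\S 7.3]{Po}. Theorem~\ref{T.short} is a form of his scaling
argument, and the difficulty is to find such a loop that survives in a closed manifold. Several of our
other ingredients have a history. The $4$-dimensional family of Section~\ref{S.gluing} is a version of
the one that Kronheimer \cite{Kr} associates to a sphere of square $-3$. Hind, Pinsonnault and Wu
\cite{HPW} relate the isometries of a lens space to compactly supported symplectomorphisms of its
symplectization. The homotopy groups of symplectomorphism groups of the small rational surfaces
involved are computed in \cite{Pi,AP}. The use of a Hopf invariant of a family of holomorphic spheres
is due to McDuff \cite{M1}; see \cite{SW} for Gromov--Witten classes in mapping spaces.

Here are some examples. The last three are established in Section~\ref{S.examples}.

\begin{Example}
A closed surface has no non-trivial null class. In positive genus, $\Ham(X)$ is simply connected.
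For the sphere, $\pi_1(\Ham(S^2))=\bbz_2$, and the generator has positive norm \cite{LM2,Po}.
\end{Example}

\begin{Example}\label{E.product}
Let $M$ be the toric surface obtained from $\bbc P^2$, with lines of large integral area, by three
blow-ups of sizes $2$, $1$ and $1$. Let $T^2$ be an elliptic curve of area $1$. Then
$\Null(M\times T^2)$ contains $\bbz^2$.
\end{Example}

\begin{Example}
Let $Y$ be a rational elliptic surface. A local modification of $S^2\times Y$ along an elliptic fibre
gives a simply connected symplectic $6$-manifold $X$ such that $\Null(X)$ contains $\bbz^2$.
\end{Example}

\begin{Example}
For the surface $M$ of Example~\ref{E.product}, every Hofer ball around the identity contains a
$2$-sphere that has infinite order in $\pi_2(\Ham(M))$.
\end{Example}

\section{Preliminaries}\label{S.prelim}

Cohomology has real coefficients, and a symplectic form is {\bf integral} if its periods are
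integers. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\bbb(r)$ for the open ball of radius
$r$ in $\bbc^2$. We fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ near $[0,1]$
and $0$ near $[2,\infty)$. Let $G=SU(2)$, with diagonal circle $T$, and let $q_+=[1:0]$ and
$q_-=[0:1]$ be the fixed points of $T$ in $\bbc P^1$.

The two halves will overlap in the {\bf cone} $\calc=(\bbc^2-\{0\})/\bbz_3$, where $\bbz_3$ acts by
scalars. We give $\calc$ the form $\omega_\calc=c\,dd^c|z|^2$, for a constant $c>0$ to be chosen in
Lemma~\ref{L.outer}, and denote its radial primitive by $\lambda_\calc$. The circle $S^1/\bbz_3$ acts
freely on $\calc$, with moment map
$$h=c|z|^2/3 .$$
The reduced space at level $a$ is $\bbc P^1$, with area $3a$. The fibres of $\calc\to\bbc P^1$ are
called {\bf rays}. The group $G$ acts on $\calc$, preserving $\lambda_\calc$ and $h$.
Adding a point at infinity to each ray gives a complex surface $\bar\calc=\calc\cup\sigma$, where
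$\sigma=\bbc P^1$ has square $3$. Near $q_+\in\sigma$, it has coordinates $(z_2/z_1,z_1^{-3})$.

To build the outer half, let $V_0\subset\bbc^2\times\bbc P^2$ be the closure of the graph of
$(u,v)\mapsto[u^3:uv:v^3]$. Over the middle affine chart of $\bbc P^2$, it is isomorphic to
$\bbc^2/\bbz_3$, with
$$u=z_1^2z_2,\qquad v=z_1z_2^2 .$$
Over the other two charts it is isomorphic to $\bbc^2$, with coordinates $(u,v/u^2)$ and $(v,u/v^2)$.
Let $V$ be the complement of the singular point in $V_0$. Then
$$V=\calc\cup D_+\cup D_- ,$$
where $D_+$ and $D_-$ are the strict transforms of the $u$-axis and the $v$-axis. The action of $T$ on
$\calc$ extends to $V$, with weight $1$ on $u$ and weight $-1$ on $v$. Since
$(z_2/z_1,z_1^{-3})=(u\cdot v/u^2,\,v/u^2)$, the identity of $\calc$ extends to a holomorphic map
$V\to\bar\calc$ that contracts $D_\pm$ to $q_\pm$. This identifies $V$ with the blow-up of $\bar\calc$
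at $q_+$ and $q_-$, minus the strict transform of $\sigma$.

\begin{Lemma}\label{L.outer}
For suitable $c>0$, $h_0>0$ and $R\geq 3$, there is a $T$-invariant K\"ahler form $\omega_V$ on $V$
such that
\begin{enumerate}
\item[(i)] $\omega_V=\omega_\calc$ on the set $\{h<h_0\}$, and this set lies over $\bbb(1/2)$;
\item[(ii)] $\omega_V$ is the standard form of $\bbc^2$ over the complement of $\bbb(R)$;
\item[(iii)] the rays over $q_+$ and $q_-$ have area $1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Start with the sum of the standard form on $\bbc^2$ and the Fubini--Study form for which lines have
area $1$. The closures in $V_0$ of the two rays are lines in $\{0\}\times\bbc P^2$, so (iii) holds.
On $\calc$ this form is $dd^c\varphi$, where
$$\varphi=\pi(|u|^2+|v|^2)+\log(1+|z_1|^6+|z_2|^6).$$
Choose $c>0$ with $2c<\min_{|z|=1}\varphi$. On $\{|z|\leq1\}$, replace $\varphi$ by a regularized maximum
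\cite[Lemma I.5.18]{De} of $\varphi$ and $c(1+|z|^2)$. The new function is strictly plurisubharmonic.
It equals $\varphi$ near $|z|=1$ and $c(1+|z|^2)$ near $0$. This gives (i), and it preserves (iii) by
Stokes' theorem.

Far from the origin, our form differs from the standard one by $dd^c\log(|u|^6+|uv|^2+|v|^6)$.
Multiply the logarithm by $\chi(2|(u,v)|/R)$. On $\bbb(R)-\bbb(R/2)$, the second derivatives of the
product are $O(R^{-2}\log R)$. Hence, for large $R$, the form remains K\"ahler and satisfies (ii).
\end{proof}

The inner half replaces the vertex of the cone by an exact symplectic manifold. It is the complement
of an ample curve, as in Biran's decomposition \cite{Bi}.

\begin{Lemma}\label{L.inner}
There is a symplectic $4$-manifold $(W,d\lambda)$ containing $\calc$ as an open subset, with
$\lambda|_\calc=\lambda_\calc$, such that $F=W\cup\sigma$ is diffeomorphic to the one-point blow-up of
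$\bbc P^2$. For every $a>0$, there exist
\begin{enumerate}
\item[(i)] an embedded sphere $E\subset F$ of square $-1$ that is symplectic in $W$, and that coincides
near $\{h\geq a\}$ with the ray over $q_-$;
\item[(ii)] a smooth fibration of $F$ by spheres $f_q$, $q\in\sigma$, such that $f_q\cdot E=1$ and $f_q$
coincides in $\{h\geq a\}$ with the ray over $q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $F_0$ be the blow-up of $\bbc P^2$ at a point, with exceptional curve $E$. Let $\sigma_0$ be the
strict transform of a smooth conic through that point. It is an ample section of the ruling of
$F_0$, has square $3$, and meets $E$ transversally in one point. Choose a K\"ahler form Poincar\'e dual
to $\sigma_0$, so that $\sigma_0$ has area $3$. A neighborhood of $\sigma_0$ is then symplectomorphic to
the part $\{1-\eta\leq h\leq1\}$ of the symplectic cut of $\calc$ at level $1$, for some $\eta>0$.

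By \cite[Lemma 2.3]{Go}, we may move $E$ through symplectic surfaces until it is orthogonal to
$\sigma_0$. After a further $C^1$-small move, it is a ray near $\sigma_0$. Using $G$, we take this to be
the ray over $q_-$. By the uniqueness of tubular neighborhoods, a smooth isotopy of the ruling makes
its fibres agree with the rays near $\sigma_0$.

Let $W$ be the union of $F_0-\sigma_0$ and $\{h\geq1-\eta\}\subset\calc$ along their common collar.
The symplectic form of $W$ is exact, because it is exact on $F_0-\sigma_0$. As $H^1(S^3/\bbz_3)=0$,
it has a primitive $\lambda$ that equals $\lambda_\calc$ on $\{h\geq1-\eta\}$. The Liouville flow of
$\lambda$ is complete, and in negative time it extends the inclusion of $\{h\geq1-\eta\}$ to an embedding of
$(\calc,\lambda_\calc)$. A radial reparametrization identifies $F$ with $F_0$.

This proves (i) and (ii) for $a=1$. The Liouville flow is conformally symplectic and acts on $\calc$
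by dilations. Applying it gives (i) and (ii) for every $a$.
\end{proof}

We also need the standard relation between curvature and Hofer length (compare \cite[Chapter 9]{Po}).
For $k\geq2$, regard $S^k$ as the cube $I^k$ with its boundary collapsed to a point $s_0$, and use
coordinates $(r,y_1,\dots,y_{k-1})$. Let $P\to S^k$ be a smooth bundle with a closed $2$-form $\tau$
that is non-degenerate on the fibres. Suppose that, near $s_0$, the pair $(P,\tau)$ is the product with
$(X,\omega)$. The $\tau$-orthogonal complements of the fibres form a connection, and we write
$\partial^\sharp$ for the horizontal lift of a vector field $\partial$. Let $\phi_y$ be the holonomy along
the loop $r\mapsto(r,y)$.

\begin{Lemma}\label{L.holonomy}
The holonomy is a smooth map $\phi\colon(I^{k-1},\partial I^{k-1})\to(\Ham(X),{\rm id})$. Each path
$y_1\mapsto\phi_y$ has Hofer length at most $2\sup|\tau(\partial_r^\sharp,\partial_{y_1}^\sharp)|$.
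If $[\phi]=0$ in $\pi_{k-1}(\Symp(X))$, then $P$ is trivial as a bundle of symplectic manifolds.
\end{Lemma}

\begin{proof}
Fix $y_2,\dots,y_{k-1}$, and trivialize $P$ over the resulting square by parallel transport in the
$r$-direction. Then $\tau=\omega+\eta\wedge dy_1+L\,dr\wedge dy_1$. Here $\eta$ is a family of $1$-forms
on $X$ that vanishes for $r=0$, and $L=\tau(\partial_r^\sharp,\partial_{y_1}^\sharp)$. Since $\tau$ is
closed, $\partial_r\eta=d_XL$. At $r=1$, the form $\tau$ is the pull-back of $\omega$ under
$(y_1,x)\mapsto\phi_y(x)$. Hence the path is generated by the Hamiltonian
$\pm\big(\int_0^1L\,dr\big)\circ\phi_y^{-1}$. The last assertion holds because $\phi$ is the clutching
map of $P$.
\end{proof}

\section{Gluing in families}\label{S.gluing}

For $a>0$, let $W_a=W-\{h\geq a\}$.

\begin{Definition}\label{D.Q}
For $g\in G$, let $Q_g$ be the symplectic $4$-manifold obtained from the disjoint union of $V$ and
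$W_{h_0}$ by identifying $z\in\{h<h_0\}\subset V$ with $gz\in W_{h_0}$. These manifolds are the fibres
of a smooth bundle $\calq\to G$. We write $Q=Q_1$.
\end{Definition}

Fix a smooth radial self-map of $\bbc^2$ that sends $\bbb(1/2)$ to $0$, preserves $\bbb(1)$, and is the
identity outside $\bbb(1)$. Compose it with the projection $V\to\bbc^2$, and extend by $0$ over
$W_{h_0}$. This gives a smooth proper map $p\colon\calq\to\bbc^2$. We write $\calq(r)$ and $Q_g(r)$ for
the preimages of $\bbb(r)$.

Let $B$ be a closed manifold and $\psi\colon B\to G$ a smooth map. The bundle $\psi^*\calq$ is the union
of $B\times V$ and $B\times W_{h_0}$. The pull-back of $\lambda_\calc$ under the gluing map
$(b,z)\mapsto\psi(b)z$ is $\lambda_\calc+\beta$, where
$$\beta_{(b,z)}(\dot b,\dot z)=\lambda_\calc\big(\psi(b)^{-1}d\psi(\dot b)\,z\big).$$
Thus $\beta$ involves only differentials from $B$, and its coefficients are real quadratic forms in $z$.
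For $0<\eps<h_0/2$, the formulas
\begin{equation}\label{E.tau}
\tau_\eps^Q=\omega_V+d\big(\chi(h/\eps)\,\beta\big)\ \text{ on }B\times V,
\qquad
\tau_\eps^Q=d\lambda\ \text{ on }B\times W_\eps
\end{equation}
agree on the overlap. They define a closed $2$-form on $\psi^*\calq$ that restricts to the symplectic
form of each fibre.

We now insert this family into a closed manifold.

\begin{Definition}\label{D.pair}
A {\bf framed pair} consists of closed connected integral symplectic manifolds $(N,\omega_N)$ and
$(Z,\omega_Z)$, of dimensions $2n$ and $2n-4$, together with a symplectic embedding of
$Z\times\bbb(R+3)$ into $N$. Its {\bf modification} is the closed symplectic manifold $X=X(N,Z)$ obtained
from $N$ by replacing $Z\times\bbb(R+3)$ with $Z\times Q(R+3)$.
\end{Definition}

The replacement makes sense by Lemma~\ref{L.outer}(ii). In an integral manifold $N$, any closed connected
symplectic submanifold of codimension $4$ with trivial normal bundle gives a framed pair, once
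$\omega_N$ is multiplied by a large integer.

Let $k\geq2$ and $B=S^k\times Z$. An element of $\pi_k(\Map(Z,G),1)$ is represented by a smooth map
$\psi\colon B\to G$ that equals $1$ near $\{s_0\}\times Z$. In $S^k\times N$, replace $B\times\bbb(R+3)$
with $\psi^*\calq(R+3)$. This gives a bundle
$$P_\psi\longrightarrow S^k ,$$
with fibres $X_s$, which is the product with $X$ near $s_0$. It carries a closed $2$-form $\tau_\eps$,
equal to $\omega_Z+\tau_\eps^Q$ on the new part and to $\omega_N$ elsewhere. The map $p$ induces a smooth
map $P_\psi\to N$, which we also denote by $p$.

\begin{Theorem}\label{T.short}
For small $\eps$, the form $\tau_\eps$ is non-degenerate on the fibres of $P_\psi$. Its holonomy defines
a homomorphism
$$\Gamma\colon\pi_k(\Map(Z,G),1)\longrightarrow\pi_{k-1}(\Ham(X)).$$
Every class in the image of $\Gamma$ is represented by spheres lying in arbitrarily small Hofer balls
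around the identity. For $k=2$, the image is contained in $\Null(X)$.
\end{Theorem}

\begin{proof}
Outside the shell $B\times\{\eps\leq h\leq2\eps\}$, the form $\tau_\eps$ is a product form in one of the two
trivializations in \eqref{E.tau}. There it is non-degenerate on the fibres, and it vanishes on pairs
of horizontal vectors.

On the shell, measure tensors with the flat metric of $\calc$ and a fixed metric on $B$. We have
$|z|=O(\sqrt\eps)$ and $|dh|=O(\sqrt\eps)$. Consider
$$d\big(\chi(h/\eps)\beta\big)=\eps^{-1}\chi'(h/\eps)\,dh\wedge\beta+\chi(h/\eps)\,d_\calc\beta
+\chi(h/\eps)\,d_B\beta .$$
The first two terms pair $T\calc$ with $TB$, and they are $O(\sqrt\eps)$. The last involves only $TB$,
and it is $O(\eps)$. Hence, on the shell,
\begin{equation}\label{E.close}
\tau_\eps=\omega_Z+\omega_\calc+O(\sqrt\eps),
\end{equation}
which is non-degenerate on the fibres for small $\eps$. Moreover, the horizontal lift of a coordinate
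field $\partial$ is $\partial+\partial'$, where $\partial'$ is tangent to $Z\times\calc$ and is $O(\sqrt\eps)$.
Each of the four terms of $\tau_\eps(\partial_r+\partial_r',\partial_{y_1}+\partial_{y_1}')$ is therefore
$O(\eps)$. By Lemma~\ref{L.holonomy}, the paths $y_1\mapsto\phi_y$ have Hofer length $O(\eps)$. They start
at the identity, and for $k=2$ there is just one of them, the loop $\phi$ itself.

The holonomy depends smoothly on $\eps$ and on $\psi$, while the form on the fibre over $s_0$ does not
vary. So $[\phi]$ is independent of $\eps$, and it depends only on the homotopy class of $\psi$.
Juxtaposing cubes in the $y_1$-direction shows that $\Gamma$ is a homomorphism. Letting $\eps$ tend to
$0$ completes the proof.
\end{proof}

\section{Spheres of minimal area}\label{S.spheres}

We first describe the homology of $Q_g$. Let $\kappa_g\colon Q_g\to F$ be the inclusion on $W_{h_0}$, and
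on $V$ the map $V\to\bar\calc$ followed by $g$. These maps fit together to a smooth map
$\kappa\colon\calq\to F$. The map $\kappa_g$ identifies $Q_g$ with $F_g-\tilde\sigma$, where $F_g$ is the
blow-up of $F$ at $gq_+$ and $gq_-$, and $\tilde\sigma$ is the strict transform of $\sigma$. The exceptional
spheres $E_\pm$ of this blow-up are the closures of $D_\pm$.

Choose $a<h_0$, and take $E$ and $f_q$ as in Lemma~\ref{L.inner}. Let $\Sigma_\pm\subset Q_g$ be the strict
transform of $f_{gq_\pm}$. These two spheres are disjoint. Let
$$A=[E]-[E_+]\in H_2(Q_g;\bbz),\qquad K=\{g\in G\mid gq_+=q_-\}.$$
The circle $K$ is a coset of $T$, and $1\notin K$. For $g\in K$, the strict transform $S_g$ of $E$ is an
embedded sphere in the class $A$. In the part $h\geq a$ of $V$ it is the ray over $q_+$, and it meets
$D_+$ transversally at the single point $u=0$. The map $p$ sends $\Sigma_\pm$ and $S_g$ to $0$. We have
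\begin{equation}\label{E.numbers}
\Sigma_\pm\cdot\Sigma_\pm=-1,\qquad A\cdot\Sigma_+=0,\qquad A\cdot\Sigma_-=1,\qquad A\cdot A=-2 .
\end{equation}

\begin{Lemma}\label{L.homology}
The classes $\Sigma_+$, $\Sigma_-$ and $A$ form a basis of $H_2(Q_g;\bbz)$, and each has area $1$. The
modification $X$ of a framed pair is integral, and $\pi_1(X)\approx\pi_1(N)$.
\end{Lemma}

\begin{proof}
The sphere $\tilde\sigma$ has square $1$, so a tubular neighborhood of it is bounded by $S^3$. Hence $Q_g$
is simply connected, and $H_2(Q_g;\bbz)=\tilde\sigma^\perp$ is free of rank $3$. The three classes form a
basis because their intersection matrix has determinant $-1$.

Their areas do not depend on $g$, since \eqref{E.tau} is closed. For $g\in K$, each of the spheres
$\Sigma_\pm$ and $S_g$ is obtained from the closure of a ray over $q_\pm$ in $V$ by replacing the part
$h<a$ with a disc in $W$. The part removed and the disc inserted have the same area, namely the
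integral of $\lambda$ over their boundary. So the areas are $1$, by Lemma~\ref{L.outer}(iii).

The form $\omega_Q-p^*\omega_{\bbc^2}$ has compact support. Its class in $H^2_c(Q)$ is integral, because
$H^2_c(Q;\bbz)\approx H^2(Q;\bbz)$. Its pull-back to $Z\times Q$, extended by zero, is $\omega_X-p^*\omega_N$.
Thus $X$ is integral. The last statement follows from van Kampen's theorem.
\end{proof}

Choose a compatible almost complex structure $J_W$ on $W$ that is standard near $\{h\geq a\}$ and
makes $E$ holomorphic. It extends to $F$. Together with the complex structure of $V$, it defines a
compatible structure $J_g$ on $Q_g$, for which $\kappa_g$ is holomorphic.

We use the following fact from \cite{HLS}. For an embedded holomorphic sphere of square $d$ in an almost
complex $4$-manifold, the linearized Cauchy--Riemann operator induces an operator on the normal bundle.
This operator has index $2d+2$, and it is injective if $d<0$. In particular, the linearized operator of
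$S_g$ has a $2$-dimensional cokernel $O_g$, and its kernel consists of the infinitesimal
reparametrizations.

\begin{Lemma}\label{L.local}
There is a $J_g$-holomorphic sphere in the class $A$ if and only if $g\in K$, and then $S_g$ is the only
one. For $g\in K$, the derivative of the Cauchy--Riemann equation with respect to $g$ induces an
isomorphism $T_gG/T_gK\to O_g$.
\end{Lemma}

\begin{proof}
Let $w\colon S^2\to Q_g$ be holomorphic, in the class $A$. Then $\kappa_g\circ w$ is holomorphic and
represents $[E]$. As $E\cdot E=-1$, positivity of intersections shows that it parametrizes $E$. As
$A\cdot E_+=1$, the image of $w$ meets $D_+$. Hence $gq_+$ lies in $E\cap\sigma=\{q_-\}$. So $g\in K$, and $w$
parametrizes $S_g$.

Suppose that $\dot g\in T_gG$ maps to zero in $O_g$. Then there are a path $g_t$ with initial velocity
$\dot g$ and maps $w_t\colon S^2\to Q_{g_t}$ that are holomorphic to first order in $t$, with $w_0$
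parametrizing $S_g$. Since $S_g$ is transverse to $D_+$, we may reparametrize so that $w_t(0)\in D_+$.
The maps $\kappa_{g_t}\circ w_t$ form a first order holomorphic deformation of $E$ in $F$. As $E\cdot E<0$,
its velocity is everywhere tangent to $E$. But $\kappa_{g_t}(w_t(0))=g_tq_+$ moves in $\sigma$, which is
transverse to $E$. Therefore $\dot gq_+=0$, that is, $\dot g\in T_gK$. Conversely, $T_gK$ maps to zero. The
induced map is thus an injection between two planes.
\end{proof}

Now fix a framed pair and a map $\psi\colon B=S^k\times Z\to G$ as in Section~\ref{S.gluing}. We may assume
that $\psi$ is transverse to $K$. Choose a compatible structure $J_Z$ on $Z$. We define almost complex
structures $J^s$ on the fibres $X_s$ as follows.

The part of $X_s$ that lies in $\psi^*\calq$ is a bundle over $Z$. Give its fibres the structures $J_g$.
In the trivialization $B\times V$, lift a vector $e\in TZ$ to
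$$\big(e,\ -\chi(h/\eps)\,\psi^{-1}d\psi(e)\,z\big).$$
For $h<\eps$, this is the product lift in the other trivialization, so it extends over $W_\eps$. Let
$J^s$ act on the lifted vectors by $J_Z$. The projection to $Z$ is then holomorphic. Extend $J^s$ over
the rest of $N$ as a compatible structure that is independent of $s$.

We take $a<\eps$. Outside the shell, $J^s$ is then compatible with $\tau_\eps$. On the shell, it differs
from the product structure of $Z\times\calc$ by $O(\sqrt\eps)$, with a constant that does not depend on
$a$ or $J_W$. By \eqref{E.close}, we can fix $\eps$ so small that $\tau_\eps$ tames every $J^s$.

The class $A$ gives a class in each $H_2(X_s;\bbz)$, still denoted by $A$. It has area $1$. It has
$c_1(A)=0$, by the adjunction formula for $S_g$. Let $\calm$ be the space of pairs consisting of a
point $s\in S^k$ and an unparametrized $J^s$-holomorphic sphere in the class $A$.

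\begin{Proposition}\label{P.moduli}
The parametrized moduli space $\calm$ is regular. It is identified with $\psi^{-1}(K)\subset B$, the point
$b$ corresponding to the sphere $S_{\psi(b)}$ in the fibre of $\psi^*\calq$ over $b$. Up to one overall sign,
this identification preserves orientations.
\end{Proposition}

\begin{proof}
Let $w$ be a $J^s$-holomorphic sphere in the class $A$. The spheres $\Sigma_-$ sweep out a closed
submanifold of codimension $2$ in $X_s$, and $w$ meets it by \eqref{E.numbers}. If $w$ left
$\psi^*\calq(R+3)$, it would pass through a point whose image in $\bbc^2$ has norm $R+\frac32$. Over the unit
ball around that image, the form and the almost complex structure are products with the standard
ones. The monotonicity inequality for holomorphic curves in $\bbc^2$ would give $w$ an area of at least
$\pi>1$. So $w$ stays in $\psi^*\calq(R+3)$.

The projection of $w$ to $Z$ is holomorphic. It has area $0$, because $p_*A=0$ in $H_2(N)$, so it is
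constant. Hence $w$ lies in a single $Q_g$. The map $H_2(Q_g;\bbz)\to H_2(X_s;\bbz)$ is injective, as one sees
by intersecting with classes of the form $[Z]\times C$ for $C\in H_2(Q;\bbz)$. So $w$ represents $A$ in $Q_g$,
and Lemma~\ref{L.local} identifies $\calm$ with $\psi^{-1}(K)$.

The linearized operator of $w$ in $X_s$ preserves the subbundle $w^*TQ_g$. On the quotient, it induces
the standard operator of a trivial bundle, which is onto and has the constant vectors in $TZ$ as its
kernel. Regularity of the parametrized problem therefore amounts to the surjectivity of
$$T_bB\xrightarrow{\ d\psi\ }T_gG/T_gK\longrightarrow O_g .$$
This holds by transversality and Lemma~\ref{L.local}. The tangent space of $\calm$ is the kernel of this
map. It is oriented by the orientation of $B$ and the canonical orientation of $O_g$. The second arrow
is an isomorphism that depends only on $g$, and $K$ is connected. This proves the last statement.
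\end{proof}

Let $\cala\subset\calq$ be the $3$-manifold formed by the spheres $S_g$, for $g\in K$. By
Proposition~\ref{P.moduli}, the universal curve over $\calm$ is the $S^2$-bundle $\psi^*\cala\subset P_\psi$.

\begin{Corollary}\label{C.bounds}
Suppose that $\Gamma[\psi]$ vanishes in $\pi_{k-1}(\Symp(X))$. Then $\calm$ bounds a compact oriented manifold
$\caln$, the bundle $\psi^*\cala$ extends to an oriented $S^2$-bundle $\pi\colon\calu\to\caln$, and its inclusion
into $P_\psi$ extends to a smooth map $\calu\to P_\psi$ that sends every fibre to a sphere in the class $A$.
\end{Corollary}

\begin{proof}
By Lemma~\ref{L.holonomy}, we may identify $P_\psi$ with $S^k\times X$, so that the $J^s$ become tame
structures on $(X,\omega)$. The space of tame structures is contractible. Hence this family is homotopic
to the constant family $J^{s_0}$. The latter has no holomorphic sphere in the class $A$, since $1\notin K$.

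Because $\omega$ is integral and $A$ has area $1$, every stable map of genus zero in the class $A$ is a
simple sphere with smooth domain. The transversality and compactness theorems for such spheres
\cite[Chapters 3 and 5]{MS} now apply. For a generic homotopy with the given regular ends, the
parametrized moduli space is a compact oriented manifold $\caln$ with boundary $\calm$. We let $\calu$ be its
universal curve.
\end{proof}

\section{Cohomology constraints}\label{S.coh}

In this section, we find an obstruction to the cobordism of Corollary~\ref{C.bounds}. We omit pull-backs
of forms from the notation when no confusion can arise, and write $\pi_!$ for integration along the fibres.

\begin{Lemma}\label{L.primitive}
Let $\pi\colon\calu\to\caln$ be an oriented $S^2$-bundle over a compact manifold, possibly with boundary.
Let $\xi$ and $\xi_-$ be closed $2$-forms on $\calu$ with $\pi_!\xi=0$, $\pi_!\xi_-=1$ and $\xi\wedge\xi_-=0$.
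Then there is a $1$-form $\alpha$ such that
$$d\alpha=\xi\qquad\text{and}\qquad\pi_!(\alpha\wedge\xi_-)=0 .$$
It is unique up to the addition of an exact form. We call it a {\bf normalized primitive} of $\xi$.
\end{Lemma}

\begin{proof}
By the Leray--Hirsch theorem, $\xi=\pi^*\xi_0+d\alpha_0$ for some closed form $\xi_0$ on $\caln$. Then
$$d\,\pi_!(\alpha_0\wedge\xi_-)=\pi_!\big((\xi-\pi^*\xi_0)\wedge\xi_-\big)=-\xi_0 ,$$
so $\alpha=\alpha_0-\pi^*\pi_!(\alpha_0\wedge\xi_-)$ has both properties. The difference of two solutions is
closed, and hence has the form $\pi^*\delta+d\varphi$. The second condition gives
$\delta+d\,\pi_!(\varphi\,\xi_-)=0$, so the difference is exact.
\end{proof}

We next construct the forms to which this lemma will be applied. For $t\in T$, there is a diffeomorphism
$Q_{gt}\to Q_g$ that is the identity on $W_{h_0}$ and acts by $t$ on $V$. These maps define a free action of
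$T$ on $\calq$. So $\calq$ is the pull-back of a bundle $\bar\calq\to G/T=\bbc P^1$, where the coset $gT$
corresponds to $gq_+$. The whole of $\cala$ projects onto one sphere $\bar S$, in the fibre of $\bar\calq$ over
$q_-$. The spheres $\Sigma_\pm$ form disjoint $S^2$-bundles $\bar\Sigma_\pm$ in $\bar\calq(3)=\calq(3)/T$.

Let $\xi_\pm$ be Thom forms of $\bar\Sigma_\pm$, with disjoint compact supports in $\bar\calq(3)$. By
\eqref{E.numbers},
\begin{equation}\label{E.xi}
\int_A\xi_+=0,\qquad\int_A\xi_-=1,\qquad\xi_+\wedge\xi_-=0 .
\end{equation}
Let $\mu$ be a $4$-form of integral $1$ on $\bbc^2$, supported in a small ball around $(2,0)$. We also regard
$\mu$ as a form on $V$, and hence on $\calq$. The following lemma computes the Hopf invariant.

\begin{Lemma}\label{L.hopf}
There is a $3$-form $\zeta$ with compact support in $\calq(3)$ such that
$$d\zeta=\xi_+\wedge\xi_++\mu\qquad\text{and}\qquad\int_\cala\zeta=\pm1 .$$
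\end{Lemma}

\begin{proof}
A function $u\colon G\to\bbc=D_+$ defines a section of $\calq$. It descends to $\bar\calq$ if
$u(gt)=t_{11}^{-1}u(g)$ for all $t\in T$. Let $\bar s_0$ and $\bar s_1$ be the sections of $\bar\calq$ defined by
$u=0$ and by $u=\overline{g_{21}}$. They are homotopic in $\bar\calq(3)$. The first is a section of
$\bar\Sigma_+$. The second misses $\bar S$, because $g\mapsto\overline{g_{21}}$ maps $K$ diffeomorphically onto
the unit circle.

The normal bundle of $\bar\Sigma_+$ has degree $-1$ on each fibre $\Sigma_+$. Its Euler class is therefore
Poincar\'e dual to $-[\bar s_0]+m[\Sigma_+]$, for some integer $m$. Let $\mu_1$ be a Thom form of $\bar s_1$
with small support, and let $\rho$ be an area form of integral $1$ on $\bbc P^1$. Then
$$\xi_+\wedge\xi_++\mu_1-m\,\rho\wedge\xi_+=d\zeta_0$$
for some $\zeta_0$ with compact support in $\bar\calq(3)$. We have $\int_\cala\zeta_0=0$, since $\cala$ projects
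onto the surface $\bar S$.

Now pass to $\calq$. On $G$ we have $\rho=d\vartheta$ for a $1$-form $\vartheta$, and
$\int_\cala\vartheta\wedge\xi_+=0$ by \eqref{E.xi}. The form $\mu$ is a Thom form of the section $u=2$. The sections
$$u_r(g)=(1-r)\,\overline{g_{21}}+2r\qquad(0\leq r\leq1)$$
form an isotopy from $u=\overline{g_{21}}$ to $u=2$. Integrating Thom forms along this isotopy gives a
form $\zeta_1$, with compact support in $\calq(3)$, such that $d\zeta_1=\mu-\mu_1$. Up to sign,
$\int_\cala\zeta_1$ is the intersection number of $\cala$ with the trace of the isotopy. This trace lies in
$G\times D_+$, which $\cala$ meets transversally along $K\times\{0\}$. The function $(g,r)\mapsto u_r(g)$ has
exactly one zero on $K\times[0,1]$, at $\overline{g_{21}}=-1$ and $r=1/3$, and this zero is non-degenerate.
Hence $\int_\cala\zeta_1=\pm1$. We take $\zeta=\zeta_0+\zeta_1+m\,\vartheta\wedge\xi_+$.
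\end{proof}

To use this in a closed manifold, we must account for the term $\mu$. Let $\iota\colon Z\to N$ be the
inclusion of $Z\times\{0\}$.

\begin{Definition}\label{D.admissible}
A class $\nu\in H^*(Z)$ is {\bf admissible} if its Gysin image $\iota_!\nu$ lies in the ideal of $H^*(N)$
generated by the kernel of $\iota^*\colon H^2(N)\to H^2(Z)$. If $\nu$ has degree $\dim Z+k-3$, the
{\bf $\nu$-degree} of a map $\psi\colon S^k\times Z\to G$ is
$$\deg_\nu\psi=\int_{S^k\times Z}\psi^*{\rm vol}_G\wedge\nu ,$$
where ${\rm vol}_G$ is a volume form of integral $1$. It is a homomorphism $\pi_k(\Map(Z,G),1)\to\bbr$.
\end{Definition}

\begin{Theorem}\label{T.order}
Let $(N,Z)$ be a framed pair with modification $X$, and let $k=2$ or $3$. Suppose that
$\deg_\nu\psi\neq0$ for some admissible class $\nu$. Then $\Gamma[\psi]$ has infinite order in
$\pi_{k-1}(\Symp(X))$, and hence in $\pi_{k-1}(\Ham(X))$.
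\end{Theorem}

\begin{proof}
Both $\Gamma$ and $\deg_\nu$ are homomorphisms. So it is enough to assume that $\Gamma[\psi]$ vanishes in
$\pi_{k-1}(\Symp(X))$, and to show that $\deg_\nu\psi=0$. Let $\calu\to P_\psi$ be given by
Corollary~\ref{C.bounds}, with $\partial\calu=\psi^*\cala$.

Represent $\nu$ by a closed form. The form $\mu\wedge\nu$, extended by zero to $N$, represents
$\pm\iota_!\nu$. By admissibility, we may write
$$\mu\wedge\nu=\sum_i\ell_i\wedge\eta_i+d\zeta_N$$
on $N$. Here the $\eta_i$ are closed, and the $\ell_i$ are closed $2$-forms that vanish on $Z\times\bbb(3)$.
Pull these forms back to $P_\psi$ by $p$. The forms $\xi_\pm$ and $\zeta$ pull back to $\psi^*\calq(3)$ and
extend by zero to $P_\psi$, and so do their products with $\nu$. By Lemma~\ref{L.hopf},
\begin{equation}\label{E.relation}
d(\zeta\wedge\nu-\zeta_N)=\xi_+\wedge(\xi_+\wedge\nu)+\sum_i\ell_i\wedge\eta_i\qquad\text{on }P_\psi .
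\end{equation}

Each of the forms $\xi_+$ and $\ell_i$ has integral zero over $A$, and its product with $\xi_-$ vanishes. By
Lemma~\ref{L.primitive}, they have normalized primitives $\alpha$ and $\alpha_i$ on $\calu$. Equation
\eqref{E.relation} and Stokes' theorem give
\begin{equation}\label{E.stokes}
\int_{\partial\calu}\zeta\wedge\nu=\int_{\partial\calu}\zeta_N+\int_{\partial\calu}\alpha\wedge\xi_+\wedge\nu
+\sum_i\int_{\partial\calu}\alpha_i\wedge\eta_i .
\end{equation}

We claim that every term on the right vanishes. The map $p$ is constant on the fibres of
$\partial\calu\to\calm$, which disposes of the first term. For the other terms, the uniqueness in
Lemma~\ref{L.primitive} allows us to replace $\alpha$ and $\alpha_i$ by any normalized primitives over
$\calm$. The $\ell_i$ vanish on $\partial\calu$, so we may take $\alpha_i=0$. On $\partial\calu$, the forms $\xi_\pm$
are pulled back from the $2$-sphere $\bar S$, where $\xi_+$ has a primitive $\bar\alpha$ by \eqref{E.xi}. The
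$3$-forms $\bar\alpha\wedge\xi_-$ and $\bar\alpha\wedge\xi_+$ on $\bar S$ are zero. The vanishing of the first
shows that $\bar\alpha$ is normalized, and the vanishing of the second proves the claim.

It remains to evaluate the left side of \eqref{E.stokes}. Integrating $\zeta$ along the fibres of
$\cala\to K$ gives a $1$-form $\theta$ on $K$, with $\int_K\theta=\pm1$ by Lemma~\ref{L.hopf}. Let $g\in K$ be a
regular value of $\psi\colon\psi^{-1}(K)\to K$. By transversality, it is also a regular value of
$\psi\colon B\to G$. Using the orientations of Proposition~\ref{P.moduli}, we obtain
$$0=\int_{\partial\calu}\zeta\wedge\nu=\pm\int_{\psi^{-1}(K)}\psi^*\theta\wedge\nu
=\pm\int_{\psi^{-1}(g)}\nu=\pm\deg_\nu\psi .$$
This completes the proof.
\end{proof}

\begin{Corollary}\label{C.rank}
Let $(N,Z)$ be a framed pair for which every class in $H^{\dim Z-1}(Z)$ is admissible. Then $\Null(X)$
contains a free abelian group of rank $b_1(Z)$.
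\end{Corollary}

\begin{proof}
Let $\theta_1,\dots,\theta_r\colon Z\to S^1$ represent a basis of $H^1(Z;\bbz)$. Let
$\psi_0\colon S^2\times S^1\to G$ be a smooth map of degree one that equals $1$ near $\{s_0\}\times S^1$, and put
$\psi_j=\psi_0\circ({\rm id}\times\theta_j)$. The $\nu$-degree of $\sum_jm_j[\psi_j]$ is
$$\int_Z\Big(\sum_jm_j\,d\theta_j\Big)\wedge\nu .$$
By Poincar\'e duality, this is non-zero for some $\nu$ unless all the $m_j$ vanish. So the classes
$\Gamma[\psi_j]$ are linearly independent, by Theorem~\ref{T.order}. They are null by Theorem~\ref{T.short}.
\end{proof}

\section{Examples of manifolds with null classes}\label{S.examples}

We now exhibit framed pairs to which the preceding results apply.

\begin{Theorem}\label{T.simply}
For all $n\geq3$ and $r\geq1$, there is a closed simply connected symplectic manifold $X$ of dimension $2n$
such that $\Null(X)$ contains $\bbz^r$.
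\end{Theorem}

\begin{proof}
Let $Y$ be the blow-up of $\bbc P^2$ at the base points of a generic pencil of curves of degree $d$, where
$(d-1)(d-2)\geq r$. Let $C\subset Y$ be a smooth fibre of the pencil. Set
$$N=Y\times\bbc P^1\times\bbc P^{n-3},\qquad Z=C\times\{{\rm pt}\}\times\bbc P^{n-3}.$$
The normal bundle of $Z$ is trivial, so a large multiple of an integral K\"ahler form makes $(N,Z)$ a framed
pair. Since $N$ is simply connected, so is $X$, by Lemma~\ref{L.homology}. A class of degree $\dim Z-1$ is
sent by $\iota_!$ to $H^{2n-1}(N)=0$, and is therefore admissible. As $b_1(Z)=(d-1)(d-2)$, the theorem
follows from Corollary~\ref{C.rank}.
\end{proof}

To obtain K\"ahler examples, give $\bbc P^2$ the Fubini--Study form whose lines have integral area
$m>\pi(R+3)^2$. It contains $\bbb(R+3)$ in the complement of a line, so $(\bbc P^2,{\rm pt})$ is a framed pair.
Let $M$ be its modification.

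\begin{Theorem}\label{T.product}
The manifold $M$ is symplectomorphic to the toric blow-up of $\bbc P^2$ with sizes $2$, $1$ and $1$.
Let $Z$ be any closed connected integral symplectic manifold, possibly a point. Then
\begin{enumerate}
\item[(a)] $\Null(Z\times M)$ contains a free abelian group of rank $b_1(Z)$;
\item[(b)] some class of infinite order in $\pi_2(\Ham(Z\times M))$ is represented inside every Hofer ball
around the identity.
\end{enumerate}
\end{Theorem}

\begin{proof}
The manifold $M$ contains a symplectic sphere of square $1$ and area $m$. By \cite{M2}, it is obtained
from $\bbc P^2$ by blow-ups away from a line, which corresponds to that sphere. By Lemma~\ref{L.homology}
and \eqref{E.numbers}, the orthogonal complement of the line has the orthogonal basis $\Sigma_+$,
$\Sigma_-$, $A+\Sigma_-$. These classes have square $-1$ and areas $1$, $1$, $2$. They are therefore the
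exceptional classes. The first statement follows from the uniqueness of symplectic blow-ups of
$\bbc P^2$ with given sizes \cite{M3}.

The pair $(Z\times\bbc P^2,Z)$ is framed, and its modification is $Z\times M$. Let $\ell$ be the hyperplane
class of $\bbc P^2$. Then $\iota^*\ell=0$ and $\iota_!\nu=\pm\ell^2\nu$, so every class $\nu$ is admissible.
Part (a) follows from Corollary~\ref{C.rank}. For (b), let $\psi\colon S^3\times Z\to G$ be the projection to
$S^3$ followed by a map of degree one, and let $\nu$ be the orientation class of $Z$. Then
$\deg_\nu\psi=1$, and we apply Theorems~\ref{T.short} and~\ref{T.order}.
\end{proof}

Theorem~\ref{T.simply} and Theorem~\ref{T.product}(b) give the results announced in the Introduction.

\begin{Corollary}\label{C.main}
In every dimension $2n\geq6$, there is a closed simply connected symplectic manifold $X$ for which the
Hofer pseudo-metric on the universal cover of $\Ham(X)$ is degenerate. In every dimension $2n\geq4$, there
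is a closed symplectic manifold $X$ for which no Hofer ball around the identity is contractible in
$\Ham(X)$ with its $C^\infty$-topology. \qed
\end{Corollary}

\begin{thebibliography}{HPW}

\bibitem[AP]{AP} S.~Anjos and M.~Pinsonnault, The homotopy Lie algebra of symplectomorphism groups of
3-fold blow-ups of the projective plane, \emph{Math. Z.} 275 (2013).

\bibitem[Bi]{Bi} P.~Biran, Lagrangian barriers and symplectic embeddings, \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem[De]{De} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[Go]{Go} R.~Gompf, A new construction of symplectic manifolds, \emph{Ann. of Math.} 142 (1995).

\bibitem[HH]{HH} J.-C.~Hausmann and T.~Holm, Simple Hamiltonian manifolds, arXiv preprint (December 2010),
version of August 2013.

\bibitem[HPW]{HPW} R.~Hind, M.~Pinsonnault and W.~Wu, Symplectomorphism groups of non-compact manifolds,
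orbifold balls, and a space of Lagrangians, \emph{J. Symplectic Geom.} 14 (2016).

\bibitem[Ho]{Ho} H.~Hofer, On the topological properties of symplectic maps,
\emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem[HLS]{HLS} H.~Hofer, V.~Lizan and J.-C.~Sikorav, On genericity for holomorphic curves in
four-dimensional almost-complex manifolds, \emph{J. Geom. Anal.} 7 (1997).

\bibitem[Kr]{Kr} P.~Kronheimer, Some non-trivial families of symplectic structures, preprint, Harvard
University.

\bibitem[LM1]{LM1} F.~Lalonde and D.~McDuff, The geometry of symplectic energy, \emph{Ann. of Math.} 141 (1995).

\bibitem[LM2]{LM2} F.~Lalonde and D.~McDuff, Hofer's $L^\infty$-geometry: energy and stability of
Hamiltonian flows, I and II, \emph{Invent. Math.} 122 (1995).

\bibitem[LS]{LS} F.~Lalonde and Y.~Savelyev, On the injectivity radius in Hofer's geometry,
\emph{Electron. Res. Announc. Math. Sci.} 21 (2014).

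\bibitem[M1]{M1} D.~McDuff, Examples of symplectic structures, \emph{Invent. Math.} 89 (1987).

\bibitem[M2]{M2} D.~McDuff, The structure of rational and ruled symplectic 4-manifolds,
\emph{J. Amer. Math. Soc.} 3 (1990).

\bibitem[M3]{M3} D.~McDuff, From symplectic deformation to isotopy, in \emph{Topics in symplectic
4-manifolds}, International Press, 1998.

\bibitem[M4]{M4} D.~McDuff, Geometric variants of the Hofer norm, \emph{J. Symplectic Geom.} 1 (2002).

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second
edition, Amer. Math. Soc., 2012.

\bibitem[Pi]{Pi} M.~Pinsonnault, Symplectomorphism groups and embeddings of balls into rational ruled
4-manifolds, \emph{Compos. Math.} 144 (2008).

\bibitem[Po]{Po} L.~Polterovich, \emph{The geometry of the group of symplectic diffeomorphisms},
Birkh\"auser, 2001.

\bibitem[SW]{SW} I.~Smith and A.~Ward, Mapping-space Gromov--Witten classes and the Fano variety of lines,
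arXiv:2611.05324.

\end{thebibliography}

\end{document}
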